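\documentclass{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Lie}{\mathcal L}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Non-trapping Convex Balls that are Not Lens Rigid in Dimension Three and Above}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In every dimension $n\geq 3$ we construct two non-trapping metrics on a ball, Euclidean near its boundary and conformal to each other, which have the same lens data but are not related by an isometry fixing the boundary. This disproves the lens rigidity conjecture for non-trapping manifolds with strictly convex boundary. The metrics are built from thin shells at the equator of the round sphere, joined by perturbations whose effects cancel along geodesics.
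\end{abstract}

\tableofcontents

\section{Introduction}
Let $(M,g)$ be a compact Riemannian manifold with strictly convex boundary. It is \textit{non-trapping} if every geodesic reaches the boundary in finite time.
\begin{definition}
The scattering relation sends each inward unit vector at $\partial M$ to the velocity with which its geodesic exits. The lens data consist of the scattering relation and the exit time. The metric is lens rigid if its lens data determine it up to a diffeomorphism fixing $\partial M$.
\end{definition}
For simple manifolds, lens rigidity is Michel's conjecture \cite{Mi}, proved for surfaces in \cite{PU}. The examples of C. Croke and B. Kleiner \cite{CK} show that it can fail when some geodesics are trapped. The lens rigidity conjecture asserts that it holds for all non-trapping manifolds; see \cite{SU,SUVZ} for the problem and its history. We show that it is false from dimension three on, even with a strictly convex boundary, within a conformal class, and for metrics arbitrarily close to each other.
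\begin{theorem}\label{main}
Let $n\geq3$. There is a smooth non-trapping metric $g$ on a closed ball $M\subset\mathbb R^n$, Euclidean near $\partial M$, and there are functions $f_0^\mu,f_1^\mu\in C_c^\infty(\operatorname{int}M)$ tending to $0$ in $C^\infty$ as $\mu\to0$, with the following property. For small $\mu\neq0$, the metrics
\begin{equation}
g_0=e^{2f_0^\mu}g,\qquad g_1=e^{2f_1^\mu}g
\end{equation}
are non-trapping and have the same lens data, and no isometry between them fixes $\partial M$.
\end{theorem}
The positive results that allow conjugate points need a further hypothesis. Stefanov and Uhlmann \cite{SU} and Vargo \cite{Va} assume that enough geodesics are free of conjugate points, together with genericity or analyticity. Stefanov, Uhlmann and Vasy assume a convex foliation, first in a conformal class \cite{SUV1} and then in general \cite{SUV2}. A two-dimensional counterpart of their theorem appeared recently in \cite{St}. S. Amar \cite{Am}, and independently K. Lam \cite{La} and others credited in those papers, showed that for $n\geq3$ even a simple manifold may have no convex foliation. Their examples obstruct the method of \cite{SUV1,SUV2} but leave the conjecture open. Ours have conjugate points, so they do not bear on Michel's conjecture.

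A motivating observation is taken from \cite{Am}. Convexity is tested pointwise, whereas the global behaviour of geodesics is tested by integrals. A thin shell near the equator of the round sphere can therefore destroy the first and keep the second, provided that the perturbation cancels along geodesics. In \cite{Am} it cancels because it is a symmetric gradient. Our construction has a loosely analogous cancellation. Geodesics bounce between two thin shells according to a map $S$ with no bounded orbit, and the perturbation replaces $S$ by a conjugate $G^{-1}SG$. The conjugation telescopes, so it traps nothing. But it lets us choose which small balls a geodesic visits, and we choose them so that no geodesic can tell which balls contain a lens.

Several tools have precedents. Lenses with exact inverses come from Zoll metrics of revolution \cite[Chapter 4]{Be}, which also underlie \cite{CK}. Lemma \ref{words}(i) is an analogue of Glutsyuk's density theorem for mirrors \cite{Gl}. Cutting off a map with a commutator is familiar from simplicity proofs for transformation groups \cite{Ep}. Treating one direction at a time by copying a configuration goes back to discrete tomography \cite{Lo}. Everything needed is proved below.

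\section{Criteria for Equal Lens Data and for Non-trapping}

\subsection{Criterion for Equal Lens Data}
\begin{proposition}\label{lenscrit}
Let $g_0,g_1$ be non-trapping metrics with strictly convex boundary on a ball, equal outside finitely many disjoint closed balls in its interior. If they have the same scattering relation, they have the same lens data. Any isometry between them which fixes the boundary is the identity outside those balls.
\end{proposition}
\textbf{Proof:} By the first variation formula, the scattering relation determines the differential of the exit time on the connected set of strictly inward vectors. The two exit times agree for almost tangent vectors, hence everywhere. For an isometry, consider the points outside the balls at which its $1$-jet is that of the identity. This set contains the boundary and is closed. It is open by the exponential map, and the complement of the balls is connected. $\Box$

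\subsection{Criterion for Non-trapping}
In place of a convex function we use the momentum $L=g(X,\dot\gamma)$ of a vector field $X$. It satisfies $\dot L=\frac12(\Lie_Xg)(\dot\gamma,\dot\gamma)$, and it only has to increase in an integrated sense.
\begin{proposition}\label{trapcrit}
Let $\mathfrak g\geq0$ be a continuous function on a complete manifold, and call its integral over a geodesic arc the gain of the arc. Suppose that for some $\delta>0$:
\begin{enumerate}
\item[(i)] $L$ increases by at least $\delta/4$ along every arc of gain $\delta$;
\item[(ii)] no complete geodesic lies in $\{\mathfrak g=0\}$.
\end{enumerate}
Then no geodesic ray stays in a compact set.
\end{proposition}
\textbf{Proof:} Along such a ray $L$ is bounded, so its total gain is finite by (i). A limit of its time translates then contradicts (ii). $\Box$

\medskip
The next proposition lets us work in a thin tube and disregard the rest of the manifold.
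\begin{proposition}\label{extend}
Let $g$ be a metric on $(-Z,Z)\times D$, where $D$ is an open $(n-1)$-disc, and let $X=\partial_z$ be the field along the first factor. Suppose that $\Lie_Xg>0$ off a compact set $\T$. Then $g$ and $X$ extend from any compact subset containing $\T$ to $\mathbb R^n$, with $\Lie_Xg>0$ off $\T$ and $g$ Euclidean outside a ball.
\end{proposition}
\textbf{Proof:} Embed $D$ in $\mathbb S^{n-1}$, and write the Euclidean metric of $\mathbb R^n\setminus0$ as $g_E=e^{2z}(dz^2+g_{\mathbb S^{n-1}})$. Interpolate between $g$ and $g_E$ with a cutoff on $D$. Then, with monotone cutoffs in $z$, interpolate to $Cg_E$ near $z=Z$ and to $C^{-1}g_E$ near $z=-Z$. For large $C$, each interpolation preserves $\partial_zg>0$. $\Box$

\section{Concrete Example with Two Thin Shells}
We fix a large constant $\Lambda$ depending only on $n$. We then choose small parameters in the order
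\begin{equation}
\kappa\gg\delta\gg\rho\gg p_1\gg r\gg\epsilon\gg a\gg|\mu|,
\end{equation}
each sufficiently small in terms of everything constructed before it. We put $w_*=\rho/20$.

\subsection{Perturbations of a Round Corridor}
Let $\omega_0,q,e_1,\dots,e_{n-1}$ be an orthonormal basis of $\mathbb R^{n+1}$. Put $\gamma_0(t)=\cos(t)\omega_0+\sin(t)q$ and $\mathbb S^{n-1}=\mathbb S^n\cap q^\perp$. We record an oriented great circle near $\gamma_0$ by its \textit{state} $z=(\omega,\eta)\in T^*\mathbb S^{n-1}$. Here $\omega$ is its crossing point with $\mathbb S^{n-1}$ near $\omega_0$, and $\eta$ is its tangential velocity there. Normal coordinates at $\omega_0$ give canonical coordinates $z=(x,\xi)$. Let $U_1,U_2,U_3$ be the balls $|z|<\rho$, $|z|<10^2\rho$, $|z|<10^4\rho$, and put
\begin{equation}
p=|\eta|,\qquad R(\omega,\eta)=(\omega,-\eta).
\end{equation}
The momentum $L_J$ of a Killing field $J$ generates its action on states. For a function $s(p)$, the \textit{drift} $D[s]$ moves $z$ a distance $s(p)$ along its geodesic in $\mathbb S^{n-1}$. It is the time-one map of a primitive of $s$. Drifts commute with each other and with $SO(n)$, and $RD[s]R=D[-s]$.

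Let $c$ be a point within $10^5\rho$ of $\gamma_0$. Let $E\ni c$ be either $\mathbb R^{n+1}$ or a $3$-space within $10^5\rho$ of one containing $\gamma_0$. Near $\gamma_0$ the sphere is a warped product with fibre $\mathbb S^n\cap E$. A \textit{lens} replaces $d\varsigma^2$ by $(1+m(\varsigma))^2d\varsigma^2$ in the fibre metric, where $\varsigma$ is the distance to $c$ in the fibre. We call it round in the first case and cylindrical in the second. For a great circle, let $P$ be the norm of its fibre momentum, and let $\ell$ be the sine of the distance from $c$ to its projection on the fibre. For a round lens $P=1$, and $\ell=p$ if $c=q$.
\begin{lemma}\label{lens}
For every smooth even $\Psi$ supported in $|\ell|\leq \ell_0\leq10^2\rho$, there is a smooth lens which changes each great circle by the time-one map of $P\Psi(\ell)$. Its function $m$ is linear in $\Psi$ and is supported in $\sin\varsigma\leq \ell_0$.
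\end{lemma}
The \textit{corridor} is a tube around $\gamma_0$, unwound to have length $T\in2\pi\mathbb Z$, with lenses placed in different periods. Cylindrical lenses are cut off between the distances $\Lambda\delta/4$ and $\Lambda\delta/3$ from the axis. Geodesics with $|z|\leq\Lambda\delta/5$ do not see this cutoff. The \textit{size} of a lens is the $C^1$ norm of $m\,d\varsigma^2$ after the cutoff.

A \textit{block} is a sequence of lenses of total size at most $\rho$ whose composite map is the identity outside a compact subset of $U_3$. A \textit{word} is a product of blocks. Words form a group $\W$ of maps. Reflecting the lenses in $q^\perp$ shows that $R\W R=\W$. We write $\W(O)$ for the words compactly supported in $O$. A \textit{family} is a smooth path of words through the identity, and its \textit{generator} is its compactly supported Hamiltonian there.
\begin{lemma}\label{words}
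(i) Let $O\subset U_3$ be open and connected. Every $H\in C_c^\infty(O)$ of mean zero is a $C^1$ limit of generators, supported in $O$, of families in $\W(O)$. The time-one map of any Hamiltonian compactly supported in $O$ is a uniform limit of words in $\W(O)$.

(ii) Let $V_t$ be a smooth compact path of drifts with smooth Hamiltonians, or of isometries of $\mathbb S^n$, with $V_0=\mathrm{id}$. Let $K$ be compact, with $V_t(K)\subset U_1$ for all $t$. Then a smooth path in $\W(U_2)$ starting at the identity agrees with $V_t$ near $K$. There are also families which are the identity on $U_1$ and have any prescribed constant as generator there.
\end{lemma}
Both lemmas are proved in appendix \ref{appA}. By (ii), conjugating a word by a drift or an isometry gives a word, as long as its support stays in $U_1$ along the way. We use this without further comment.

\subsection{Definition of the Metric}
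\textbf{The shells.} At $t=0$ we attach to the corridor a shell with metric $dt^2+w(t)^2g_{\mathbb S^{n-1}}$, $t\leq0$. At $t=T$ we attach its mirror image. The smooth function $w$ has $w'>0$ for $t<0$, and satisfies the following conditions.
\begin{itemize}
\item $w=\cos t$ near $t=0$, and the part $w\geq1/2$ has length $\epsilon$.
\item $dt/dw=\epsilon$ for $w\leq1/2$, except on $|w-w_*|\leq2\epsilon^4$, where $dt/dw\leq2$.
\item $dt/dw=(1-w^2)^{-1/2}$ on $|w-w_*|\leq\epsilon^4$, so that this layer is round.
\end{itemize}
In a shell we use $\eta=w^2\dot\omega$, so $p$ is conserved. A geodesic with $p>0$ turns back at $w=p$, and we call its state $z$ there its \textit{apex}. It enters the shell with state $\sigma^{-1}z$ and leaves with state $\sigma z$, where
\begin{equation}
\sigma=D[\alpha],\qquad \alpha(p)=\int_{w>p}\frac{p\,dt}{w\sqrt{w^2-p^2}}=O(\epsilon)\quad(p\leq1/4).
\end{equation}
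For $p<w_*$, split $\alpha=\alpha_++\alpha_-$ into the integrals over $w>w_*$ and $w<w_*$. Then $\alpha_+$ is smooth and odd near $0$, and $\alpha_-=\epsilon\arccos(p/w_*)+O(\epsilon^2)$. With a partition of unity independent of $\epsilon$, define $s>0$ by interpolating between
\begin{equation}
s=2\alpha_-\ \ (p\leq5p_1),\qquad s=4\epsilon\ \ (6p_1\leq p\leq\rho/2),\qquad s=2\alpha\ \ (p\geq\rho).
\end{equation}
Put $S=D[s]$ and $N=D[s-2\alpha]$. Then $S=\sigma N\sigma$, and $N=D[-2\alpha_+]$ for $p\leq5p_1$. By lemma \ref{lens}, $N$ is realized by a sequence of round lenses centred at $q$, each of size at most $\rho$.

Let $\cos\tau_*=w_*$. The two round layers are isometric to neighbourhoods of the latitudes $\mp\tau_*$ in $\mathbb S^n$. Let $B_L,B_R$ be balls of the same small radius in these layers, centred at $w=w_*$, $\omega=\omega_0$. We call them a \textit{pair}. Translation by $2\tau_*$ along $\gamma_0$ gives an isometry $\iota:B_L\to B_R$. The next lemma, proved in appendix \ref{appB}, makes the corridor image one ball exactly onto the other for small $p$.
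\begin{lemma}\label{pair}
If the balls are small enough, there is a map $k$ with the following properties.
\begin{enumerate}
\item[(a)] $\sigma k\sigma^{-1}$ extends across $p=0$ to a word supported in $|x|=O(\epsilon)$, $p\leq6p_1$. It moves points by at most $C_\epsilon a$.
\item[(b)] $RkR=k$ for $p\geq p_1/8$.
\item[(c)] Suppose the corridor acts by $N\sigma k\sigma^{-1}$. A geodesic with $p\leq3p_1/2$ leaving the left shell meets $B_L$ on its way out if and only if it meets $B_R$ on its way into the right shell. In that case $\iota$ carries the first segment to the second.
\end{enumerate}
\end{lemma}

\noindent\textbf{The corridor.} Fix a disc of radius $O(\epsilon)$ about $\omega_0$ containing the base points of $\supp k$ and of the apexes of all geodesics through the pair. A \textit{circuit} of radius $\varrho=O(\epsilon)$ consists of two things:
\begin{itemize}
\item rotations $o_1,\dots,o_m\in SO(n)$ which carry this disc to disjoint discs in $|x|\leq\varrho/2$;
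\item a word $G$ with $RGR=G$, supported in $|x|\leq\varrho/2$, $p_1/4<p<\rho/2$.
\end{itemize}
A circuit has $m$ pairs $o_iB_L,o_iB_R$. With $\bar k=\prod o_iko_i^{-1}$, we fill the corridor so that from left to right it acts by
\begin{equation}\label{Phi}
\Phi=(\sigma^{-1}G^{-1}\sigma)\,N\,(\sigma G\sigma^{-1})\,(\sigma\bar k\sigma^{-1}).
\end{equation}
From right to left it acts by $R\Phi^{-1}R$. The maps from one apex to the next are therefore
\begin{equation}\label{apex}
G^{-1}SG\bar k\quad\text{(left to right)},\qquad (R\bar k^{-1}R)\,G^{-1}SG\quad\text{(right to left)}.
\end{equation}
We separate consecutive blocks, and consecutive lenses of $N$, by sections $t\in2\pi\mathbb Z$ called \textit{gates}. The two ends are gates too, and all lenses are at distance at least $1$ from the gates.

\medskip
\noindent\textbf{The walls.} Let $\hat g$ be the metric built so far. Use coordinates $(t,x)$ which are those of the shells near the ends, and Fermi coordinates in the corridor at distance at least $1/10$ from its ends. Let $J_1,J_2$ be the rotation fields of the planes $(\omega_0,e_1)$ and $(q,e_2)$. The field $J_1$ is also Killing in the shells. Put
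\begin{equation}
X=J_1+\kappa\psi(t)J_2,
\end{equation}
where $\psi=0$ in the shells and within $0.3$ of them, and $\psi=1$ beyond $0.4$. On the axis $X=Y(t)\cdot\partial_x$, with $Y=e_1$ in the shells and $Y=\cos(t)e_1+\kappa\psi\sin(t)e_2$ in Fermi coordinates. Thus $|Y|\geq\kappa$. \textit{Here we need $n\geq3$.}

Split $x=(x_\parallel,x_\perp)$ along $Y$, and define
\begin{equation}
u_\pm=\pm x_\parallel+\sqrt{|x_\perp|^2+\delta^2}-b(t),\qquad u=\varphi(u_+)-\varphi(u_-),\qquad g=e^{2u}\hat g.
\end{equation}
The function $\varphi$ vanishes on $(-\infty,0]$. It has $0<\varphi'\leq4/\kappa$ on $(0,\infty)$, with equality on $[\delta,\infty)$. The width $b$ interpolates monotonically between the following values:
\begin{itemize}
\item $\Lambda\delta$ in the corridor at distance at least $1/5$ from the gates;
\item $2\delta$ in the corridor within $1/10$ of a gate, and in the shells for $w\geq p_1/50$;
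\item $-\delta$ in the shells for $w\leq p_1/100$.
\end{itemize}
We have $u=0$ on $\T_0=\{u_\pm\leq0\}$. This set contains all the lenses, as well as $\{|x|\leq\delta/2,\ w\geq p_1/50\}$ in the shells and $\{|x|\leq\delta/2\}$ in the corridor.

Let $\mathcal N$ be the tube $|x|\leq Z$, ending at $w=p_1/200$, where $Z\gg\delta$ is small depending only on $\kappa$. On it $\pm Xu_\pm=|Y|+O_\kappa(|x|)\geq|Y|/2$, so
\begin{equation}\label{push}
Xu\geq\tfrac12|Y|\big(\varphi'(u_+)+\varphi'(u_-)\big),\qquad |du|\leq C\,Xu/|Y|.
\end{equation}
The constant depends only on $n$ in the corridor, and on $\epsilon$ in the shells. So $Xu$ vanishes exactly on $\T_0$, and $Xu\geq2$ off $\T=\{u_\pm\leq\delta\}$. The tensor $\Lie_X\hat g$ vanishes except in the lenses and where $\psi'\neq0$, and in the second region it is $O(\kappa)$. Hence $\frac12\Lie_Xg\geq\frac34(Xu)g$ off $\T$.

Since $Xx_\parallel>0$, the tube lies in a flow box of $X$ over $\{x_\parallel=0\}$. Proposition \ref{extend} extends $g$ and $X$ to $\mathbb R^n$, and we take for $M$ a large ball. We extend $\mathfrak g=Xu$ continuously and positively outside $\mathcal N$, in such a way that
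\begin{equation}\label{mono}
\dot L\geq\mathfrak g/2\quad\text{except in the part of $\T$ that lies in the corridor.}
\end{equation}

\subsection{Two Metrics have the Same Lens Data}
Section \ref{nontrap} shows that $g$ is non-trapping for every circuit. We now choose the circuit.

Fix a nonzero $\Psi$ whose round lens fits inside $B_L$. A \textit{setting} of a circuit puts a round lens of profile $\pm\mu\Psi$ at the centre of at most one ball of each pair. For small $\mu$ the resulting metric is non-trapping, since that condition is open when the boundary is strictly convex.

To a passage with apex $z$, attach $\zeta=G\bar kz$ in the left shell and $\zeta=Gz$ in the right shell. For $p\geq p_1/6$, equation \eqref{apex} and lemma \ref{pair}(b) show that consecutive passages of a $g$-geodesic are related by $\zeta\mapsto S\zeta$. An \textit{orbit} is such a sequence, marked alternately left and right, and followed while $|x|\leq\rho/2$. Orbits with $p\leq2w_*$ never touch the walls. The \textit{label}
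\begin{equation}
\lambda=(L_{\omega_0\wedge e_i})_{i=1}^{n-1}=\xi+O(|x|^2)
\end{equation}
is constant on each orbit.

A lens in one of the balls changes $\zeta$, during a passage that meets the ball, by a map that we call its \textit{kick}. Kicks are $O(\mu)$-close to the identity. A setting thus determines a map $\Xi$, which sends the orbit entering the circuit to the orbit leaving it. An identity holds \textit{over} a set if it holds on the orbits with label in that set. Since geodesics are reversible, two settings that agree over $D$ also agree over $-D$.

Below, $o(1)$ refers to $\epsilon\to0$. Each operation may shrink the sets of labels by $o(1)$. This is harmless, because the number of operations will not depend on $\epsilon$. The following lemma is proved in appendix \ref{appC}.
\begin{lemma}\label{append}
Let $p_1/2\leq|\xi_c|\leq2w_*$, $e=\xi_c/|\xi_c|$ and $\varrho=O(\epsilon)$. Put $\Omega=\{|x|\leq\varrho,\ p_1/6\leq p\leq2w_*\}$. There are a number $d=O(\epsilon)$ with $d\geq100\varrho$, and a word $A$ with $RAR=A$ supported in $d/3\leq|x|=O(\epsilon)$, $p_1/4<p<\rho/2$, as follows. If $o$ is the rotation moving $\omega_0$ by the angle $d$ towards $e$, then:
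\begin{enumerate}
\item[(a)] for $z,z'\in\Omega$, we have $z'=S^jz$ if and only if $Aoz'=S^jAoz$;
\item[(b)] $Ao$ maps $\Omega$ into $|x-de|\leq d/5$, and changes labels there by $o(1)$;
\item[(c)] $Ao$ is an even power of $S$ on $\Omega\cap\{|\lambda-\xi_c|\leq2r\}$.
\end{enumerate}
\end{lemma}
\textbf{Proof of theorem \ref{main}:}

\medskip
\noindent Step 1) \textit{One pair.} Take a single pair and $G=\mathrm{id}$. Let the setting $c_0$ put the lens $\mu\Psi$ in $B_L$, and let $c_1$ put it in $B_R$. By lemma \ref{pair}(c), a geodesic with $p\leq1.1p_1$ which travels from behind one round layer to behind the other arrives in the same state in both settings. So $\Xi_0=\Xi_1$ over $p_1/5\leq|\lambda|\leq p_1$. Both maps are the identity over $|\lambda|\geq3w_*/2$.

For small balls, a passage with $p\geq p_1/8$ meets a given ball at most once. So does an orbit. Indeed, the relevant apexes lie within $\alpha_-(p)+o(\epsilon)$ of $\omega_0$ (with $\alpha_-=0$ for $p\geq w_*$), whereas passages in the same shell are $2s\geq4\alpha_-$ apart. It follows that changing the sign of a lone lens inverts its map $\Xi$.

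\medskip
\noindent Step 2) \textit{Appending a circuit.} Consider circuits $(o_i;G)$ and $(o_j';G')$ of radius $\varrho$, whose kicks are supported in $\Omega$ for $p\geq p_1/6$. Given $\xi_c$, form the circuit
\begin{equation}
\big(o_i,\ oo_j';\ \ A\,(oG'o^{-1})\,G\big).
\end{equation}
The kicks of the first part are unchanged. Those of the second part are conjugated by $Ao$, and by (a) so is its map $\Xi'$. By (b), two settings of the second part that agreed over a set still do so. By (c), $\Xi'$ is unchanged over the ball $B(\xi_c,2r)$.

The kicks of the two parts lie over $|x|\leq d/100$ and $|x-de|\leq d/5$. Over any ball of labels of radius $2r$, at least one of the following holds throughout:
\begin{itemize}
\item $\lambda\cdot e\geq|\lambda|/2$, and orbits finish with the first part before they reach the second;
\item $\lambda\cdot e\leq-|\lambda|/2$, and the order is the opposite one;
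\item $|\lambda\cdot e|\leq0.6|\lambda|$, and no orbit meets both parts.
\end{itemize}
So the new map is the composition of the two maps in some order. Over $B(\xi_c,2r)$ it is $\Xi'\circ\Xi$.

By induction, circuits built from single pairs in this way have two properties. Over a ball of radius $2r$, the map of any setting is a composition of the maps of its individual lenses, each used once. Changing the sign of a lone lens inverts its map.

\medskip
\noindent Step 3) \textit{Covering all labels.} Suppose that such a circuit has settings $c_0,c_1$ with $\Xi_0=\Xi_1$ over $D$. Over $B(\xi_c,2r)$ write $\Xi_0=y_m\circ\dots\circ y_1$, where the $y_j$ are the maps of the individual lenses of $c_0$. Append $m+1$ further copies of the circuit, one at a time, always using $\xi_c$. For $i=0,1$, define a setting $c_i'$ as follows.
\begin{itemize}
\item The first copy has the setting $c_i$.
\item The next $m$ copies have one lens each, realizing $y_m^{-1},\dots,y_1^{-1}$ in this order.
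\item The last copy has the setting $c_{1-i}$.
\end{itemize}
Over $D$, every copy has the same map in both settings, so $\Xi_0'=\Xi_1'$. Over $B(\xi_c,2r)$,
\begin{equation}
\Xi_i'=\Xi_{1-i}\circ\Xi_0^{-1}\circ\Xi_i=\Xi_1\qquad(i=0,1).
\end{equation}
The new settings therefore agree over $D\cup B(\xi_c,2r)$.

Cover $p_1/2\leq|\lambda|\leq2w_*$ by finitely many balls of radius $r$. Starting from step 1, apply this construction once for each ball. The number of copies does not depend on $\epsilon$, so the final circuit has radius $O(\epsilon)$. Its two settings agree on all orbits with $p\geq0.21p_1$. Let $g_0,g_1$ be the corresponding metrics.

\medskip
\noindent Step 4) \textit{Conclusion.} Follow a $g_0$-geodesic from the boundary. Suppose it meets one of the balls with $p\geq0.22p_1$. That passage then belongs to a complete crossing of the circuit, free of the walls, along which $p>0.21p_1$. By step 3, we can replace the crossing by a $g_1$-geodesic with the same initial and final vectors.

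Every other encounter with a ball has $p<0.23p_1$. There $G$ is trivial, so lemma \ref{pair}(c) applies to the adjacent trip through the corridor. In each pair the two settings either coincide, or put the same lens in opposite balls. As in step 1, this trip can also be replaced. We obtain a $g_1$-geodesic with the same entry and exit vectors. By proposition \ref{lenscrit}, the lens data agree.

In the first pair, $B_L$ contains a lens for $g_0$ and none for $g_1$. An isometry fixing $\partial M$ would be the identity outside the balls, so this lens would deflect no geodesic. That contradicts lemma \ref{lens}.

Finally, define $\varsigma'$ in each lens by $d\varsigma'/\sin\varsigma'=(1+m)\,d\varsigma/\sin\varsigma$, with $\varsigma'=\varsigma$ outside it. Since $m$ is smooth, even and zero at $0$, this is a diffeomorphism. It turns the lens into $(\sin\varsigma/\sin\varsigma')^2$ times the round metric. So $g_0$ and $g_1$ take the form stated in the theorem. $\Box$

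\subsection{The Metric is Non-trapping}\label{nontrap}
\begin{proposition}
If $a$ is small enough, the metric $g$ is non-trapping for every circuit.
\end{proposition}
The danger is a geodesic that crosses only part of a block and so misses its cancellation. The narrow gates ensure that such a geodesic collects a gain much larger than the error.

\medskip
\noindent\textbf{Proof:} We verify proposition \ref{trapcrit}. Constants $C$ depend only on $n$ and $\Lambda$. Constants with a subscript $\epsilon$ may depend on the shells, but not on $a$ or on the words. Consider an arc of gain at most $\delta$.

\medskip
\noindent Step 1) \textit{The arc in the corridor.} A \textit{run} is a component of the part of the arc in $\mathcal N\cap\{0\leq t\leq T\}$ which meets $\T$. Since $\mathfrak g\geq2$ on $\mathcal N\setminus\T$, a run stays within $C\delta$ of the axis. So it stops only at an end of the corridor or of the arc.

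By \eqref{push}, the acceleration of a run for the round metric has integral at most $C(\delta/\kappa+\rho)$ on each unit interval. A run of length at least $1/100$ is therefore almost parallel to the axis, and $t$ is monotone on it. A shorter run with both endpoints at an end of the corridor lies where $X$ is Killing for $\hat g$, so it satisfies $\dot L=\mathfrak g$.

The \textit{core} of a run is its part between the first and last gates that it meets, when these differ. Within $1/20$ of a gate the core has $|x|\leq5\delta$. Within $1/5$ of a gate we have $|Y|\geq1/2$, so \eqref{push} bounds its total acceleration there by a constant times $\delta$. Its state there thus satisfies $|z|\leq C_0\delta$, with $C_0$ independent of $\Lambda$. We take $\Lambda=10C_0$. Then a core touches the walls only within $1/5$ of the gates, and each block acts on it exactly as designed.

At most two pieces of runs remain, at the ends of the arc, and each lies between consecutive gates. On them $\dot L-\mathfrak g$ has two contributions. The lenses contribute at most $C\rho$ in total. The region $\psi'\neq0$ contributes at most $C\kappa\int|g(J_2,\dot\gamma)|\leq C\kappa\delta$, because there the arc stays within $C\delta$ of the axis and has total acceleration at most $C\delta$.

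\medskip
\noindent Step 2) \textit{Cancellation on the cores.} On cores we use $L_1=g(J_1,\dot\gamma)$. It equals $L$ at the ends of the corridor, and differs from $L$ by at most $C\kappa\delta$ at the other gates. Near the gates $\dot L_1=J_1u\geq\mathfrak g/2$, by \eqref{push}. The lenses of $N$ preserve $L_1$.

Now consider one of the three words in \eqref{Phi}. If the state lies in $U_3$ at one of its gates, it does so at all of them and no wall is touched, so the word acts exactly. Otherwise all its blocks act trivially. In either case the blocks of a word, or of any part of it, change $L_1$ by at most $C\rho$.

A \textit{turn} is a part of the arc between two consecutive complete crossings of $N$. Suppose that, during a turn, the state enters a conjugate of $G^{\pm1}$ at a point of its support. Then $|x|=O(\epsilon)$ and $p>p_1/5$ in the adjacent shell, and the whole turn avoids the walls. By $RGR=G$ and lemma \ref{pair}(b), the words before and after the shell cancel. The turn acts by $\sigma^2$, which preserves $L_1$. In all other turns the only word that can act is $\sigma\bar k\sigma^{-1}$, and it changes the state by at most $C_\epsilon a$.

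Combining this with \eqref{mono} and step 1, an arc of gain $\delta$ with $\nu$ turns satisfies
\begin{equation}\label{total}
\Delta L\geq\delta/2-C(\kappa\delta+\rho)-C_\epsilon a\nu.
\end{equation}

\noindent Step 3) \textit{The number of turns.} Suppose the gain is at most $c$, where $c$ is small depending on the shells. By \eqref{push} and Gronwall's inequality, a passage in a shell stays within $C_\epsilon c$ of the $\hat g$-geodesic with the same entry vector. It must have $p\geq p_1/200$. Otherwise it would cross the layer $p_1/200\leq w\leq p_1/100$, where $\mathfrak g\geq2$.

Let $z_j$ be the states at which the arc successively enters $N$. By step 2,
\begin{equation}
z_{j+1}=\sigma^2Nz_j+O_\epsilon(c+a)=Sz_j+O_\epsilon(c+a).
\end{equation}
The bounded function $-\langle\omega_0,\eta\rangle$ has derivative $p\langle\omega_0,\omega\rangle\geq p/2$ along a drift of unit speed. So $S$ increases it by at least some $c_\epsilon>0$ on these states. For small $c$ and $a$, the number of turns is therefore bounded independently of $a$ and of the words.

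Cutting an arc of gain $\delta$ into arcs of gain at most $c$, we get $\nu\leq C_\epsilon$. For small $a$, \eqref{total} now gives condition (i).

\medskip
\noindent Step 4) \textit{Geodesics without gain.} A geodesic in $\T_0$ cannot remain forever in a shell and the first $1/4$ of the corridor, where the metric is a warped product. If $p\neq0$, then $\omega$ runs along a great circle at speed at least $p$. If $p=0$, the geodesic is radial. By step 1, a complete geodesic in $\T_0$ would thus make infinitely many turns, contrary to step 3. This is condition (ii). $\Box$

\medskip
We close with a remark on the mechanism. By \cite{SUV1}, a convex foliation would exclude the example, because it allows the balls to be examined one at a time. Non-trapping is an integrated condition and gives no such access. It is compatible with a geometry in which no geodesic meets just one of the balls.

\section{Declarations}
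\textbf{Use of AI.} This paper, including its proofs, was produced by an AI system.

\appendix
\section{Proof of the properties of lenses and words.}\label{appA}
We often cut off a map $v$ by taking $[v,h]=vhv^{-1}h^{-1}$. Directly from the definition,
\begin{equation}\label{comm}
[v,h]=v\ \text{ off }h(\supp v),\qquad \supp[v,h]\subset\supp h\cup v(\supp h).
\end{equation}
If $v_t$ has generator $H$, then $[v_t,h]$ has generator $H-H\circ h^{-1}$. We also use Euler's scheme: a product of $j$ steps of length $1/j$, taken from smooth families, converges uniformly to the flow of their generators as $j\to\infty$.

\medskip
\noindent\textbf{Proof of lemma \ref{lens}:} A geodesic of a warped product projects to a geodesic of the fibre, and its base motion depends only on $P$. Put
\begin{equation}
I(\ell)=2\int_{\sin\varsigma>\ell}m(\varsigma)\sqrt{1-\ell^2/\sin^2\varsigma}\,d\varsigma.
\end{equation}
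By Clairaut's relation, the lens rotates the fibre geodesic about $c$ by $-I'(\ell)$ and lengthens it by $I-\ell I'$. Since $P\ell$ is the angular momentum about $c$, this is the time-one map of $-PI(\ell)$. Write $-\Psi(\ell)=f(\ell^2)$, and take
\begin{equation}
m(\varsigma)=\frac2\pi\sin^2\varsigma\cos\varsigma\int_{0}^\infty f''(\sin^2\varsigma+v)\frac{dv}{\sqrt v}.
\end{equation}
The identity $\int_{v_0}^{v_1}\sqrt{(v-v_0)/(v_1-v)}\,dv=\pi(v_1-v_0)/2$ gives $I=-\Psi$. The function $m$ is smooth, even and $O(\varsigma^2)$, so the metric is smooth. $\Box$

\medskip
\noindent\textbf{Proof of lemma \ref{words}(i):} We use only blocks of size at most $\rho/2$. Rescale states by a factor $\nu\to0$. The Hamiltonians of suitably scaled round lenses centred near $\gamma_0(t)$ then converge smoothly to $\Psi(|x\cos t+\xi\sin t-c|)$. Take three of them, with nonzero radial limits $H_1(x)$, $H_2(\xi)$ and $H_3(x\pm\xi-c)$, and with flows $\phi_i^s$.

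The supports of the first two meet only near $z=0$. So for small parameters, $[\phi_3^{s_3},[\phi_2^{s_2},\phi_1^{s}]]$ is a block supported near $0$. Its generator in $s$, divided by $s_2s_3$, tends to $\pm\{H_3,\{H_2,H_1\}\}$.

Suppose a distribution on $O$ annihilates the generators of all such blocks, and of their images under isometries, that are supported in $O$. Averaging over small isometries, we may assume that it is smooth near a given point, and we move that point to $0$. Let $l$ be its differential there. Poisson brackets have mean zero, so letting $\nu\to0$ gives
\begin{equation}
0=\int l\,\{H_3,\{H_2,H_1\}\}=\pm\int(\partial_v\Delta H_3)(x\pm\xi-c)\,H_1(x)H_2(\xi)\,dx\,d\xi,
\end{equation}
where $v$ is defined by $\{l,H_3\}=\partial_vH_3$. If $l\neq0$, then $v\neq0$ for one choice of sign. The last integral, as a function of $c$, is then a convolution of nonzero compactly supported functions, so it cannot vanish identically.

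Hence the distribution is constant. The generators form a vector space, and the Hahn--Banach theorem gives the first assertion. For the second, correct the mean of the Hamiltonian inside a tiny ball away from its support, which changes the flow by at most the diameter of that ball. Then apply Euler's scheme. $\Box$

\medskip
\noindent\textbf{Proof of lemma \ref{words}(ii):} Let $v$ be the map of a lens of sufficiently small size. Suppose that a translate of the ball $3U_1$ inside $U_2$ misses the support of its Hamiltonian. By (i), there is $h\in\W(U_2)$ such that $h^{-1}(2U_1)$ misses that support. Write $h=\prod h_i$ with blocks of size at most $\rho/2$. Then $[v,h]=\prod(vh_iv^{-1})\cdot h^{-1}$ lies in $\W(U_2)$, and it equals $v$ on $2U_1$ by \eqref{comm}.

This applies to a small drift, after cutting off its Hamiltonian at $p=3\rho$. A Hamiltonian which is constant for $p\leq2.5\rho$ gives the last assertion.

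It also applies to small rotations. Take a cylindrical lens with $E=\operatorname{span}(\omega_0,q,e_1)$ and $\ell(\gamma_0)=10\rho$. Let $\Psi$ be supported in $|\ell|\leq20\rho$, with $\Psi(\ell)=t\ell$ on $[5\rho,15\rho]$. On $2U_1$ its Hamiltonian is $tP\ell=\pm tL_J$, where $J$ rotates the plane $E\cap c^\perp$. The conjugates of $J$ by small isometries span $\mathfrak{so}(n+1)$. So every isometry near the identity is a product of such rotations, with smoothly varying parameters.

Finally, write $V_t$ as the product of the maps $V_{it/j}V_{(i-1)t/j}^{-1}$ with $j$ large. $\Box$

\section{Proof that one ball can be imaged onto the other.}\label{appB}
We prove lemma \ref{pair}. For $0\leq\tau\leq\tau_*$, let $D_\tau$ be the drift which carries the state of a great circle at latitude $-\tau$ to its state at the equator. Let $\iota_\tau$ be the translation by $2\tau$ along $\gamma_0$, and put $E_\tau=D_\tau\iota_\tau D_\tau$. Then $E_{\tau_*}$ expresses $\iota$ in terms of the states at the two levels $w=w_*$.

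Each factor fixes $z=0$. By lemma \ref{words}(ii), a smooth path $\tilde E_\tau\in\W(U_2)$ agrees with $E_\tau$ on a fixed ball about $0$. We choose $p_1\leq w_*/10$ so that this ball contains $|z|\leq10p_1$. This choice does not involve $\epsilon$.

The map $E_\tau$ fixes every state with $x=0$, because $\iota_\tau$ takes $\gamma_0(-\tau)$ to $\gamma_0(\tau)$ and fixes the $e_i$. So the path $E_\tau$ has a Hamiltonian $H_\tau=O(|x|^2)$. Put
\begin{equation}
K=\{|x|\leq a,\ |\xi|\leq2p_1\},\quad K^+=\{|x|\leq2a,\ |\xi|\leq3p_1\},\quad O=\{|x|<20a,\ |\xi|<4p_1\}.
\end{equation}
Cut $H_\tau$ off in $O\setminus K^+$ and correct its mean there. This gives $H_\tau'\in C_c^\infty(O)$ of mean zero and $C^1$ norm $O(a)$.

\medskip
\noindent\textit{An exact word close to the identity.} By lemma \ref{words}(i), choose two words which approximate translations:
\begin{itemize}
\item $h_1$, supported in $|x_2|<4a$, with $h_1^{-1}(K^+)$ disjoint from $\overline{U}_2$;
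\item $h_2\in\W(O)$, with $h_2^{-1}(K^+)\subset\{x_2>5a\}$.
\end{itemize}
By \eqref{comm}, the family $t\mapsto[[\tilde E_{\tau+t}\tilde E_\tau^{-1},h_1],h_2]$ lies in $\W(O)$ and equals $E_{\tau+t}E_\tau^{-1}$ near $K^+$. After first adjusting a constant by lemma \ref{words}(ii), its generator is $H_\tau$ there. So the generator differs from $H_\tau'$ by a function of mean zero supported in the connected set $O\setminus K^+$.

Approximate this difference with a family in $\W(O\setminus K^+)$, and compose the two families. By continuity, finitely many such corrections serve for all $\tau$. Since $E_\tau(K)\subset\operatorname{int}K^+$, Euler's scheme gives $k_0\in\W(O)$ which equals $E_{\tau_*}$ on $K$ and moves all points by $O(a)$.

\medskip
\noindent\textit{Symmetrization.} Let $\chi$ vanish below $p_1/20$ and equal $1$ above $p_1/15$. The flow of $\pm\chi(|\xi|)\,x\cdot\xi$ contracts $\overline O$ into $p<p_1/10$ in bounded time. Cut it off away from these trajectories, and approximate it within $a$ by a word $h_3$ supported in $p_1/25<|\xi|<5p_1$, $|x|=O(a)$. Then $k_1=[k_0,h_3]$ equals $k_0$ for $p\geq p_1/10$. It is supported in $p>p_1/30$, $|x|=O(a)$, and it moves points by $O(a)$. Put
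\begin{equation}
k_i'=D[-\alpha_-]\,k_i\,D[\alpha_-],\qquad k=k_0'\,(Rk_1'R).
\end{equation}
The two factors of $k$ are supported within $O(a)$ of $x=-\alpha_-\xi/|\xi|$ and $x=+\alpha_-\xi/|\xi|$ respectively. Since $a\ll\epsilon$, they commute, and (b) follows. We have $\sigma k_0'\sigma^{-1}=D[\alpha_+]k_0D[-\alpha_+]$, and the other factor is supported away from $p=0$. This gives (a).

In (c), the map from the left level $w=w_*$ to the right one is $D[\alpha_-]kD[-\alpha_-]$, which equals $E_{\tau_*}$ on $K$. For small balls, $K$ contains the relevant states through $B_L$, and $E_{\tau_*}(K)$ contains those through $B_R$. This proves (c). $\Box$

\section{Proof that circuits can be appended.}\label{appC}
We prove lemma \ref{append}. Put $p_c=|\xi_c|$ and $d=2j_0s(p_c)$. The integer $j_0$ is large and independent of $\epsilon$, so that $d\geq100(\varrho+C_1\epsilon)$ for a constant $C_1$ chosen below.

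Let $\Sigma\subset\mathbb S^{n-1}$ be the great sphere equidistant from $\omega_0$ and $o\omega_0$. For a state with direction near $e$, let $\theta$ be its signed distance from $\Sigma$ along its geodesic. Let $(x_\perp,\xi_\perp)\in T^*\Sigma$ be its crossing data. Then $(\theta,p,x_\perp,\xi_\perp)$ are canonical coordinates, in which $S$ adds $s(p)$ to $\theta$. The rotation $o$ is the time-$d$ map of $L_J=\cos|x_\perp|\sqrt{p^2-|\xi_\perp|^2}$.

\medskip
\noindent\textit{A smooth model.} Put
\begin{equation}
F_0=dp_c+2j_0\int_{p_c}^ps-dL_J.
\end{equation}
Its flow $V_t$ commutes with all drifts, and $V_1=S^{2j_0}o^{-1}$. Consider the $S$-invariant tubes
\begin{equation}
Z_i=\{|p-p_c|\leq ir,\ |\xi_\perp|\leq ir,\ |x_\perp|\leq id\}.
\end{equation}
Let $F=\beta F_0$, where $\beta$ is a product of cutoffs in $p$, $\xi_\perp$ and $x_\perp$, equal to $1$ on $Z_4$ and supported in $Z_5$.

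The function $s/\epsilon$ converges uniformly on $[p_1/6,\rho/2]$ to a positive continuous function. Hence on $Z_5$ we have $|\nabla_{p,\xi_\perp}F_0|\leq\vartheta d$ and $|F_0|\leq C\vartheta rd$ for small $\epsilon$, where $\vartheta\to0$ as $r\to0$. We fix $r$ so that, starting from $|x_\perp|\leq d$, the flow of $F$ up to time one changes $\theta$ and $x_\perp$ by less than $d/100$. This flow preserves $p$, and it changes $\xi_\perp$ by $O(\epsilon^2)$. It remains to approximate it by a word, keeping exactly both its commutation with $S$ and its equality with $V_t$ inside $Z_3$.

\medskip
\noindent\textit{An exact transition.} Put
\begin{equation}
O=\{|\theta|<C_1\epsilon,\ p_1/4<p<8w_*,\ |\xi_\perp|<6r,\ |x_\perp|<10d\}.
\end{equation}
Let $O'$ be a slightly larger box, which extends $5\epsilon$ further in $\theta$. By lemma \ref{words}(ii), some family equals $V_t$ on $O'$, with generator $F_0$ there. Take its commutator with a word supported on the side $\theta>0$ of $\Sigma$, whose inverse sweeps $O'\cap\{\theta\geq\epsilon\}$ out of $U_2$. This gives a family $v_t$ which, on $O'$, is the identity for $\theta\leq0$ and equals $V_t$ for $\theta\geq\epsilon$.

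Let $\tilde S$ be a word which agrees on $O'$ with $D[\tilde s]$. Here $0\leq\tilde s\leq4\epsilon$, with $\tilde s=s$ for $p\leq3w_*$ and $\tilde s=0$ for $p\geq4w_*$. For small $t$, the family $[v_t,\tilde S]$ is the identity, with generator zero, on
\begin{equation}
O_0=O\cap\big(\{|\theta|>6\epsilon\}\cup\{p>5w_*\}\big).
\end{equation}
The region of large $p$ lets us bend $Z_4$ around its support. Choose $f(\theta)$ compactly supported in $|\theta|<C_1\epsilon$, with $f'=5w_*$ for $|\theta|\leq7\epsilon$ and $-p_1/10\leq f'\leq5w_*$ everywhere. This fixes $C_1$. The Hamiltonian shear $p\mapsto p+f'(\theta)$ sends $Z_4\cap O$ into $O_0$. By lemma \ref{words}(i), so does $h^{-1}$ for some $h\in\W(O)$.

By \eqref{comm}, the family $b_t=[[v_t,\tilde S],h]$ lies in $\W(O)$, and
\begin{equation}\label{cob}
b_t=v_tSv_t^{-1}S^{-1}\quad\text{on all of }Z_4.
\end{equation}
In this formula $v_t$ is continued along the tube as the identity for $\theta\leq0$ and as $V_t$ for $\theta\geq\epsilon$.

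Let $H$ be the generator of $b_t$. By telescoping, $\bar H=\sum_jH\circ S^{-j}$ equals $F_0$ on $Z_4$. Take $\chi(\theta,p)$ supported in $|\theta|\leq5\epsilon$, with $\sum_j\chi\circ S^{-j}=1$. Then $\chi(F-\bar H)$ is compactly supported in the connected set $O\setminus Z_3$. Correct its mean in $|x_\perp|>6d$, approximate it by lemma \ref{words}(i), and multiply $b_t$ by the resulting family. Now \eqref{cob} still holds on $Z_3$, and $\bar H$ is as close to $F$ in $C^1$ as we wish on $|x_\perp|\leq6d$, $|\theta|\leq d$.

\medskip
\noindent\textit{Telescoping.} Choose $j_1$, independent of $\epsilon$, with $j_1s>2d$ on $O$. Put
\begin{equation}
A_t=b_t\,(Sb_tS^{-1})\cdots(S^{j_1}b_tS^{-j_1}).
\end{equation}
This is a word supported in $-d/100\leq\theta=O(\epsilon)$. On the middle range $d/10\leq\theta\leq d$, it has three properties for small $t$.
\begin{itemize}
\item Its generator is $\bar H$.
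\item It commutes with $S$, since $SA_tS^{-1}$ differs from $A_t$ only by the factors at the two ends.
\item Away from the boundary of $Z_3$ it equals $v_tS^{j_1+1}v_t^{-1}S^{-j_1-1}=V_t$ inside $Z_3$, by \eqref{cob}.
\end{itemize}
For large $j$, the word $A^+=(A_{1/j})^j$ is therefore close to the time-one map of $F$ on $d/5\leq\theta\leq4d/5$, $|x_\perp|\leq d$, and it commutes with $S$ there. The points of $o\Omega$ that it can move have $|\theta-d/2|\leq d/50$ and $|x_\perp|\leq d/10$. This gives (a) and (b) for $A^+$. If $z\in\Omega$ has label within $2r$ of $\xi_c$, then $V_toz$ stays well inside $Z_3$. So $A^+oz=V_1oz=S^{2j_0}z$, which is (c).

Finally, $L_J>0$ on the support of $A^+$, so $RA^+R$ has disjoint support. The word $A=A^+(RA^+R)$ commutes with $R$. It inherits (a)--(c), because $R$ preserves $\Omega$, commutes with $o$, and conjugates $S$ to $S^{-1}$. $\Box$

\end{document}
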